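\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[letterpaper,hmargin=1.3in,vmargin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Sph}{\mathbb S^{d-1}}
\newcommand{\OO}{\mathcal O}
\newcommand{\Hull}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\KK}{\mathcal K}
\newcommand{\HH}{\mathcal H}
\newcommand{\pa}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}

\title{Resonances and resonant states of almost every obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

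\begin{document}

\begin{abstract}
We prove two results on Dirichlet scattering by an arbitrary obstacle in $\RR^d$ whose boundary has undergone a small random deformation. First, a single regular trapped ray almost surely forces $r^{d-o(1)}$ resonances of modulus at most $r$ into a strip that widens at a prescribed, arbitrarily slow rate. For finitely smooth boundaries, a fixed strip of width $A$ contains at least a constant times $r^{d-C/A}$ of them. Fractal Weyl upper bounds therefore survive neither finite smoothness nor any prescribed widening of the strip. Second, in odd dimensions the resonant states are almost surely complete in the Lax--Phillips space of the convex hull, whatever the shape of the obstacle. Both results come from a nearly polynomial bound on the continued Dirichlet-to-Neumann map.
\end{abstract}

\maketitle

\section{Introduction}

We study the resonances produced when a very weak reflection is repeated many times. Suppose that a wave of frequency $r$ travels a closed loop of length $L$ and returns with its amplitude multiplied by $r^{-\beta}$. One then expects resonances at depth
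\begin{equation}\label{e:depth}
-\Im\lambda\approx\frac{\beta\log r}{L}.
\end{equation}
This has been confirmed for cone points \cite{HW}, for potentials with singularities \cite{Cu2}, and for several delta barriers on the line \cite{DMW}, \cite{Br}, where a Newton polygon decides which loops matter. In those settings the relevant lengths are bounded, so the resonances recede from the real axis at a logarithmic rate.

When rays are trapped, resonances come closer to the axis, and their number is expected to reflect the size of the trapped set. A smooth obstacle in $\RR^d$ has $O(r^d)$ resonances of modulus at most $r$ \cite{Me}, \cite{Vo}. Stable trapping can place $cr^d$ of them near the axis \cite{St}. For two smooth strictly convex bodies in $\RR^3$, on the other hand, any fixed strip contains only $O(r)$ \cite{Ik}, \cite{Ge}. For several such bodies there is the fractal Weyl bound $O(r^{1+\delta+\varepsilon})$, where $2\delta+1$ is the dimension of the trapped set \cite{NSZ}.

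Here we combine the two mechanisms. The boundary of a typical obstacle reflects weakly in all directions, and near a trapped ray there are many loops with $L$ comparable to $\log r$. For these, \eqref{e:depth} suggests a depth comparable to $\beta$. We prove that this effect occurs almost surely, and that it produces almost as many resonances as the total count allows (Theorem~\ref{t:count} and Corollary~\ref{c:count}). Given any function $A(r)\to\infty$, almost every smooth deformation of a disconnected obstacle, in a suitable random model, has $r^{d-o(1)}$ resonances with $|\lambda|\le r$ and $\Im\lambda\ge-A(r)$. For finitely smooth deformations, a fixed strip of width $A$ contains at least a constant times $r^{d-C/A}$. This applies even to two bodies arbitrarily close to balls.

We also treat the question of whether the resonant states span all waves that interact with the obstacle. It goes back to Lax and Phillips \cite{LP}, \cite{LP71}, and it underlies the singularity expansion method \cite{Ram}. We know of no published answer for obstacles beyond cases where variables separate. We show that in odd dimensions the answer is yes for almost every obstacle, with no assumption on convexity or trapping (Theorem~\ref{t:complete}). One step is deterministic: a wave that has already reached the convex hull, and is not purely outgoing, cannot leave the obstacle in finite time (Proposition~\ref{p:noexit}).

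Both theorems rest on an almost sure bound for the continued resolvent (Theorem~\ref{t:bound}). The idea that small random perturbations tame the resolvent of a non-selfadjoint operator comes from work of Hager and Sj\"ostrand. The closest precedents known to us are Sj\"ostrand's Weyl law for random semiclassical potentials \cite{Sj} and the almost sure high energy asymptotics of \cite{BS}. Analytic dependence on parameters was used to count the resonances of generic potentials in \cite{CH}, \cite{Cu1}, and boundary variations were used to prove generic simplicity in \cite{Xi}. Our argument compares two estimates of one derivative. By Hadamard's formula, the derivative of a certain kernel with respect to the boundary is quadratic in the size of that kernel. By analyticity, it is usually at most linear. Hence the kernel is usually not large.

\section{General setup}

Let $d\ge2$. Let $\OO_0\subset\RR^d$ be the closure of a bounded open set with smooth boundary $\Sigma$ and connected complement, and let $\nu$ be its outer unit normal. For each $n\ge1$ fix a partition of unity $\{\varphi_{n,i}\}_i$ on $\Sigma$, whose supports have diameter at most $2^{-n}$ and uniformly bounded overlap, such that
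\[
\varphi_{n,i}\ge0,\qquad \|\varphi_{n,i}\|_{C^k}\le C_k2^{nk},\qquad \int_\Sigma\varphi_{n,i}\ge c\,2^{-n(d-1)}.
\]
Fix a nondecreasing sequence $m(n)\ge10$ with $m(2n)\le2m(n)$, and put
\[
m_r=m(\lceil\log_2r\rceil).
\]
Thus $m_r=O(\log r)$. Let $t_{n,i}$ be independent and uniformly distributed in $[-1,1]$, and set
\begin{equation}\label{e:model}
f=\sum_{n\ge1}a_n\sum_it_{n,i}\varphi_{n,i},\qquad a_n=\varepsilon_0\,2^{-nm(n)},
\end{equation}
where $\varepsilon_0>0$ is any sufficiently small number. The \emph{random obstacle} $\OO$ is the compact set bounded by $\{x+f(x)\nu(x):x\in\Sigma\}$. Its boundary is $C^9$ with uniform bounds, and it is $C^\infty$ if $m(n)\to\infty$. We write $\Omega=\RR^d\setminus\OO$ and let $\mathbf n$ be the outer normal of $\OO$. We fix a ball $B_\rho=\{|x|<\rho\}$ and a real cutoff $\psi\in C_c^\infty(B_\rho)$ that equals $1$ near all these obstacles.

Let $P$ be the nonnegative Dirichlet Laplacian in $\Omega$. For $\Im\lambda>0$ let $R(\lambda)=(P-\lambda^2)^{-1}$, and let $R_0(\lambda)$ be the free resolvent. For $\chi\in C_c^\infty(\RR^d)$, the family $\chi R(\lambda)\chi$ continues meromorphically to $\CC$ if $d$ is odd. If $d$ is even, we use its continuation to $\{|\arg\lambda|<\pi\}$. The poles are the \emph{resonances}, and we count them with multiplicity. At a nonzero resonance, the ranges of the singular Laurent coefficients span a space whose dimension is at most the multiplicity \cite[Chapter 4]{DZ}. By \cite{Me}, \cite{SZ}, \cite{Vo},
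\begin{equation}\label{e:upper}
\#\{\text{resonances }\lambda:\ 1\le|\lambda|\le r\}=O(r^d).
\end{equation}

For $\Im\lambda>0$ and $\phi\in H^{1/2}(\pa\OO)$, let $w\in H^1(\RR^d)$ solve $(\Delta+\lambda^2)w=0$ off $\pa\OO$, with trace $\gamma w=\phi$. The exterior and interior Dirichlet-to-Neumann maps are
\[
\Lambda(\lambda)\phi=-\pa_{\mathbf n}(w|_\Omega),\qquad \Lambda_{\rm in}(\lambda^2)\phi=\pa_{\mathbf n}(w|_\OO).
\]
We regard them as operators from $H^{1/2}$ to $H^{-1/2}$. The map $\Lambda$ continues together with $R$, and its poles are resonances. All transposes below, and the brackets $\langle\cdot,\cdot\rangle$, are bilinear.

The sum $\mathcal N=\Lambda_{\rm in}+\Lambda$ is the inverse of the single layer operator $\gamma R_0\gamma^t$. Moreover $R=R_0-\mathcal P\gamma R_0$, where by Green's formula $\mathcal P\phi$ is the double layer potential of $\phi$ plus the single layer potential of $\Lambda\phi$. These identities persist under continuation. The standard bounds on $R_0$ then give, for $|\lambda|\ge2$,
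\begin{equation}\label{e:RfromL}
\|\chi R(\lambda)\chi\|_{L^2\to L^2}\le|\lambda|^Ce^{C|\Im\lambda|}\bigl(1+\|\Lambda(\lambda)\|\bigr).
\end{equation}

\section{The resolvent below the real axis}

In this section we prove the following bound.

\begin{theorem}\label{t:bound}
There is a constant $C$ such that, almost surely,
\[
\|\Lambda(\lambda)\|\le|\lambda|^{Cm_{|\lambda|}}
\]
for all $\lambda$ of sufficiently large modulus whose distance to the resonances is at least $|\lambda|^{-d-1}$. If $d$ is even we require in addition that $\Re\lambda\ge0$.
\end{theorem}

Throughout the section, constants are independent of the $t_{n,i}$, and $r$ is large.

\subsection{Reduction to the upper half plane}

For $\Im\lambda>0$ write $\lambda^\flat=e^{-i\pi}\lambda$. On $L^2(\Sph)$ define
\[
e_x(\omega)=e^{i\lambda x\cdot\omega},\qquad Eg(x)=\langle e_x,g\rangle,\qquad Jg(\omega)=g(-\omega).
\]
The continuation formula for Hankel functions says that
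\[
R_0(\lambda^\flat)=R_0(\lambda)+\kappa EJE^t,\qquad \kappa=(-1)^d\tfrac i2(2\pi)^{1-d}\lambda^{d-2}.
\]
With everything evaluated at $\lambda$, put
\[
\mathcal T=E^t\gamma^t\mathcal N\gamma E,\qquad D=\det(I+\kappa J\mathcal T).
\]
Where $D\ne0$, put
\[
\mathcal A=(\kappa^{-1}J+\mathcal T)^{-1},\qquad K(x,y)=\langle e_x,\mathcal Ae_y\rangle.
\]
The kernel $K$ is symmetric and entire in $(x,y)$. Invert $\gamma R_0(\lambda^\flat)\gamma^t$ by the Woodbury formula. Since $\Lambda_{\rm in}$ depends only on $\lambda^2$, this gives
\begin{equation}\label{e:wood}
\Lambda(\lambda^\flat)=\Lambda(\lambda)-\mathcal N\,(\gamma E\mathcal AE^t\gamma^t)\,\mathcal N.
\end{equation}
The operator in parentheses has kernel $K|_{\pa\OO\times\pa\OO}$, so our task is to bound $K$ on the obstacle.

\begin{lemma}\label{l:basic}
Let $0<h<1$, $|\lambda|\le20r$ and $\Im\lambda\ge h$. Then $\|\Lambda(\lambda)\|+\|\mathcal N(\lambda)\|\le(r/h)^C$. Fix all the random variables except one, $t=t_{n,i}$. Then $D$ and $D\mathcal A$ extend holomorphically in $t$ to the $(h/r)^C$-neighborhood of $[-1,1]$, and there
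\begin{equation}\label{e:detbound}
|D|+\|D\mathcal A\|\le\exp\bigl(C(r+\log(1/h))^d\bigr).
\end{equation}
For real $t$ with $D\ne0$ and for $x\in\RR^d$,
\begin{equation}\label{e:riccati}
\pa_tK(x,x)=-a_n\int_{\pa\OO}\varphi_{n,i}\,(\nu\cdot\mathbf n)\,q_x^2\,dS,\qquad q_x=\mathcal N\gamma K(x,\cdot).
\end{equation}
Here $\varphi_{n,i}$ and $\nu$ are extended to be constant along the normals to $\Sigma$.
\end{lemma}

\begin{proof}
Let $b(w,w')=\int(\nabla w\cdot\nabla w'-\lambda^2ww')$. Then
\[
-\Im\bigl(\bar\lambda\,b(w,\bar w)\bigr)=\Im\lambda\,\bigl(\|\nabla w\|^2+|\lambda|^2\|w\|^2\bigr).
\]
So $b$ is invertible on $H_0^1$ of any open set, with inverse bounded by $(r/h)^C$. This proves the first assertion.

Put $Fg=-[\Delta,\psi]Eg$, which is supported away from the obstacle. The $H^1$ solution with trace $\gamma Eg$ is $w=\psi Eg+z$, where $z=-R(\lambda)Fg$. Therefore
\begin{equation}\label{e:Tform}
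\langle\mathcal Tg,g'\rangle=b(\psi Eg,\psi Eg')-\langle R(\lambda)Fg,Fg'\rangle.
\end{equation}

Let $X$ be the field $a_n\varphi_{n,i}\nu$, cut off to a fixed collar of $\Sigma$ in which $\psi=1$. Its $C^1$ norm is bounded. The map $x\mapsto x+sX(x)$ carries the obstacle with parameter $t$ to the one with parameter $t+s$. The pullback of $b$ under this map is holomorphic in $s$, and it differs from $b$ by $O(|s|r^2)$ as a form on $H^1$. By a Neumann series, \eqref{e:Tform} extends holomorphically to $|s|\le(h/r)^C$, and the resolvent in it is still bounded by $(r/h)^C$.

For $k\ge Cr$, the Taylor polynomial of $e^{i\lambda x\cdot\omega}$ of degree $k$ approximates $E:L^2(\Sph)\to H^1(B_\rho)$ to within $e^{-k}$, by an operator of rank $O(k^{d-1})$. So the singular values satisfy
\[
s_j(\kappa J\mathcal T)\le(r/h)^C\exp\bigl(Cr-j^{1/(d-1)}/C\bigr).
\]
Both $|D|$ and $\|D(I+\kappa J\mathcal T)^{-1}\|$ are at most $\prod_j(1+s_j)$, and \eqref{e:detbound} follows.

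Finally, $\pa_tz$ solves the Helmholtz equation in $\Omega$ with boundary value $-(X\cdot\mathbf n)\pa_{\mathbf n}z$, and $\pa_{\mathbf n}z=-\mathcal N\gamma Eg$. Green's identity and \eqref{e:Tform} give Hadamard's formula
\[
\langle\pa_t\mathcal Tg,g\rangle=\int_{\pa\OO}(X\cdot\mathbf n)(\mathcal N\gamma Eg)^2\,dS.
\]
Since $\pa_t\mathcal A=-\mathcal A(\pa_t\mathcal T)\mathcal A$, the choice $g=\mathcal Ae_x$ gives \eqref{e:riccati}.
\end{proof}

Let $Q_r=\{|\lambda|\le4r,\ \Im\lambda>0\}$. The next estimate is crude, but it holds for every obstacle in the family.

\begin{lemma}\label{l:apriori}
There is $C_0$ such that the functions $\log|D(\lambda)|$, $\log^+\|\Lambda(\lambda)\|$ and $\log^+\|\Lambda(\lambda^\flat)\|$ have norm at most $r^{C_0}$ in $L^{5/4}(Q_r)$.
\end{lemma}

\begin{proof}
We first find a fixed $\sigma\in(0,1)$ with $|D(i\sigma)|\ge1/2$. For $\lambda=i\sigma$ and real $g$, formula \eqref{e:Tform} gives $0\le\langle\mathcal Tg,g\rangle\le b(\psi Eg,\psi Eg)$. So $\mathcal T$ is nonnegative and bounded in trace norm for $\sigma\le1$. If $d$ is odd, then $\kappa\to0$ as $\sigma\to0$, so $D\to1$. If $d$ is even, then $\kappa$ is imaginary and $J\mathcal T$ has real spectrum, so $|D|\ge1$.

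A nonnegative superharmonic function $v$ on the unit disc satisfies
\[
\|v\|_{L^{3/2}}\le Cv(p)/(1-|p|)
\]
for each point $p$ of the disc. By the Riesz representation it suffices to check this for Green functions and Poisson kernels, where it is elementary.

For $h<\sigma/2$, take $v=C(r+\log(1/h))^d-\log|D|$ on the half disc $\{|\lambda-ih|<16r,\ \Im\lambda>h\}$. It is nonnegative by \eqref{e:detbound}. After a conformal map to the unit disc we obtain
\[
\bigl\|\log|D|\bigr\|_{L^{3/2}(Q_r\cap\{\Im\lambda>h\})}\le r^C\log^d(1/h).
\]
Apply H\"older's inequality on the strips $h<\Im\lambda<2h$ and sum over dyadic $h$. This proves the bound for $\log|D|$. The other two bounds follow from it by Lemma~\ref{l:basic} and \eqref{e:wood}.
\end{proof}

\subsection{Varying the boundary}

We use the following form of the classical estimate for logarithmic derivatives.

\begin{lemma}\label{l:logder}
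Let $G$ be holomorphic in the $\eta$-neighborhood of $[-1,1]$, with $|G|\le e^B$, where $\eta\le1\le B$. Then for every $\tau>0$,
\[
\bigl|\{t\in[-1,1]:\ |G(t)|\ge e^{-B},\ |G'(t)|>\tau|G(t)|\}\bigr|\le CB(\eta\tau)^{-1/2}.
\]
\end{lemma}

\begin{proof}
Cover the set by $O(1/\eta)$ intervals of length $\eta/10$, each containing a point where $|G|\ge e^{-B}$. By Jensen's formula and the Borel--Carath\'eodory inequality, on each interval
\[
G'/G=\sum_j(t-z_j)^{-1}+O(B/\eta),
\]
with $O(B)$ terms in the sum. So the integral of $|G'/G|^{1/2}$ over the interval is $O(B\eta^{1/2})$. Sum over the intervals and use Chebyshev's inequality.
\end{proof}

\begin{proposition}\label{p:key}
For each $L\ge d+1$ there is $C$ with the following property. For every $\lambda\in Q_r$ with $\Im\lambda\ge r^{-L}$, the probability that
\[
|D(\lambda)|\ge\exp(-r^{L})\qquad\text{and}\qquad\|\Lambda(\lambda^\flat)\|>r^{Cm_r}
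\]
is at most $r^{-L-4}$.
\end{proposition}

\begin{proof}
Constants may now depend on $L$. Assume that $|D|\ge\exp(-r^L)$, and let
\[
M=\sup_{\OO\times\OO}|K|.
\]
By \eqref{e:detbound}, $\|\mathcal A\|\le\exp(2r^L)$. Truncating the Taylor series of $e_x$ and $e_y$, we find a polynomial of degree at most $r^{L+1}$ that is within $1$ of $K$ in $C^2(B_\rho\times B_\rho)$. The obstacle is a union of closed balls of a fixed radius. Markov's inequality on products of such balls gives
\begin{equation}\label{e:markov}
\|K\|_{C^2(\OO\times\OO)}\le r^C(M+1).
\end{equation}
By \eqref{e:wood}, it therefore suffices to prove $M\le r^{Cm_r}$ outside an event of the stated probability. We may assume $M\ge1$.

\emph{Step 1: some derivative is at least quadratic in $M$.} Let $\mathcal L$ be the set of points of the lattice $r^{-C_1}\mathbb Z^d$ in $B_\rho$. If $C_1$ is large, then by \eqref{e:markov} there is $x\in\mathcal L\cap\OO$ with $\sup_\OO|K(x,\cdot)|\ge M/2$.

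Inside $\OO$, the function $K(x,\cdot)$ is the single layer potential $R_0(\lambda)\gamma^tq_x$. As $\Im\lambda>0$, the kernel of $R_0(\lambda)$ is at most $r^C|y-y'|^{3/2-d}$ on $B_\rho\times B_\rho$. Hence there is $y_0\in\pa\OO$ with
\[
|q_x(y_0)|\ge r^{-C}M.
\]

Now consider the exterior solution with trace $\gamma K(x,\cdot)$. By \eqref{e:markov} its $H^1$ norm is at most $r^CM$. A bounded number of applications of the $W^{2,p}$ estimates, each costing a power of $r$, gives the same kind of bound in $C^{1,1/2}$ up to the boundary. Thus
\[
\|q_x\|_{C^{1/2}(\pa\OO)}\le r^CM.
\]
It follows that $|q_x(y)/q_x(y_0)-1|\le1/10$ whenever $|y-y_0|\le r^{-C_2}$.

Take $n=\lceil(C_2+1)\log_2r\rceil$, which is not random, and take $i$ with $\varphi_{n,i}(y_0)>0$. There is then no cancellation in the integral \eqref{e:riccati}. Since $m(n)\le Cm_r$, we conclude that
\begin{equation}\label{e:lower}
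\Bigl|\frac{\pa K(x,x)}{\pa t_{n,i}}\Bigr|\ge r^{-Cm_r}M^2.
\end{equation}

\emph{Step 2: with high probability all these derivatives are at most linear in $M$.} Fix any $x\in\mathcal L$ and any index $i$ at level $n$. Condition on all variables other than $t=t_{n,i}$, and write $k(t)=K(x,x)$. By Lemma~\ref{l:basic}, we may apply Lemma~\ref{l:logder} to the three functions
\[
D,\qquad Dk,\qquad D(k+1),
\]
with $B=2r^L$ and $\eta=r^{-C}$.

At each $t$, one of $|k|$ and $|k+1|$ is at least $1/2$. So where $|D|\ge\exp(-r^L)$, one of the last two functions has modulus at least $e^{-B}$. Subtract the logarithmic derivative of $D$ from the logarithmic derivative of that function. This gives
\begin{equation}\label{e:upperder}
|k'(t)|\le2\tau(|k(t)|+1),
\end{equation}
except with probability $r^C\tau^{-1/2}$. There are at most $r^C$ pairs $(x,i)$. If $\tau$ is a large enough power of $r$, the exceptional events have total probability at most $r^{-L-4}$.

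Outside these events, apply \eqref{e:upperder} to the pair found in Step 1. Since that $x$ lies in $\OO$, we have $|k|\le M$. With \eqref{e:lower} this gives $r^{-Cm_r}M^2\le4\tau M$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:bound}]
Fix a large $L$. By Fubini's theorem, the set of $\lambda$ for which the event of Proposition~\ref{p:key} occurs has expected area $O(r^{-L-2})$. By the Borel--Cantelli lemma, almost surely its area is at most $r^{-L}$ for all large integers $r$.

The part of $Q_r$ with $\Im\lambda<r^{-L}$ has area at most $8r^{1-L}$. By Lemma~\ref{l:apriori}, the part with $|D|<\exp(-r^L)$ has area at most $r^{C_0+1-L}$. Hence
\[
\|\Lambda(\lambda)\|+\|\Lambda(\lambda^\flat)\|\le r^{Cm_r}
\]
on $Q_r$, outside a set of area $r^{C_0+2-L}$.

Let $\mu$ be a point as in the theorem, with $r\le|\mu|<r+1$. The function $\log\|\Lambda\|$ is subharmonic on the disc of radius $r^{-d-2}$ about $\mu$, so its value at $\mu$ is at most its mean over that disc. By H\"older's inequality and Lemma~\ref{l:apriori}, the exceptional set contributes at most
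\[
Cr^{2d+4}\,r^{C_0}\,r^{(C_0+2-L)/5}
\]
to the mean. Since $C_0$ does not depend on $L$, we can choose $L$ so that this is bounded. Then $\log\|\Lambda(\mu)\|\le Cm_r\log r$.
\end{proof}

\section{Resonances generated by a trapped ray}

Let $N(r,A)$ be the number of resonances with $|\lambda|\le r$, $\Re\lambda\ge1$ and $\Im\lambda\ge-A$.

\begin{definition}
A \emph{regular trapped ray} is a bounded unit speed billiard trajectory $x(t)$, $t\ge0$, in $\overline\Omega$, whose reflection times $0<t_1<t_2<\cdots$ satisfy, for some $c>0$,
\[
t_{j+1}-t_j\ge c,\qquad \dist(x(t),\OO)\ge c\min_j|t-t_j|.
\]
\end{definition}

Any periodic ray that is nowhere tangent to the boundary is an example. Every disconnected obstacle has one, namely a shortest segment between distinct components. We make no assumption on the stability of the ray or on the rest of the trapped set.

\begin{theorem}\label{t:count}
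Almost surely the following holds. If $\OO$ has a regular trapped ray, then there is $C$ such that
\[
N(r,A)\ge C^{-1}r^{\,d-Cm_r/A}\qquad\text{for all }r\ge C\text{ and }A\ge Cm_r.
\]
\end{theorem}

\begin{corollary}\label{c:count}
Let $\OO_0$ be disconnected.
\begin{enumerate}
\item Let $A(r)\to\infty$ be given, and choose $m(n)\to\infty$ so slowly that $m_r=o(A(r))$. Then $\OO$ is smooth, and almost surely
\[
\lim_{r\to\infty}\frac{\log N(r,A(r))}{\log r}=d.
\]
\item If $m(n)$ is constant, then almost surely, for every $\varepsilon>0$, there is a fixed $A$ with $N(r,A)\ge r^{d-\varepsilon}$ for all large $r$.
\end{enumerate}
\end{corollary}

The corollary follows at once from the theorem and \eqref{e:upper}.

To prove the theorem we show that many wave packets stay near the obstacle for a logarithmic time. We then show that at such a time the propagator is close to an operator whose rank is at most the number of resonances in the strip. The first step uses Gaussian beams \cite{Ra}. They were run for logarithmic times to bound resolvents from below in \cite{BBR}. The second step is a contour deformation of the kind used in \cite{TZ}.

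\subsection{Wave packets}

Fix a regular trapped ray. Let $\chi_0\in C_c^\infty(\Omega;[0,1])$ have small support and equal $1$ near $x(0)$. Let $\chi\in C_c^\infty(\RR^d;[0,1])$ equal $1$ on a large ball containing $\OO$ and the ray. For $z=(y,\eta)\in\RR^{2d}$ put
\[
g_z(x)=\chi_0(x)(r/\pi)^{d/4}\exp\bigl(ir\eta\cdot(x-y)-r|x-y|^2/2\bigr).
\]

\begin{lemma}\label{l:beam}
There is $b_0>0$ with the following property. If $T\ge1$, $r\ge e^{b_0T}$ and $|z-(x(0),\dot x(0))|\le e^{-b_0T}$, then
\[
\|\chi e^{-iT\sqrt P}g_z\|\ge3/4.
\]
\end{lemma}

\begin{proof}
Direct calculation gives $\|(P-r^2|\eta|^2)g_z\|=O(r^{3/2})$, and hence
\begin{equation}\label{e:freq}
\|(\sqrt P-r|\eta|)g_z\|=O(r^{1/2}).
\end{equation}
The trapped ray has $O(T)$ reflections up to time $T$, and they are uniformly transversal. So for large $b_0$, the trajectory $(y(t),\xi(t))$ starting from $z$ stays close to it up to time $T+1$. It has the same sequence of reflections, and the linearized flow along it has norm at most $e^{CT}$.

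On each segment, slightly prolonged into the obstacle, take the leading order Gaussian beam of \cite{Ra}:
\[
(r/\pi)^{d/4}a(t)e^{ir\Phi},\qquad \Phi=\xi\cdot(x-y(t))+\tfrac12S(t)(x-y(t))\cdot(x-y(t)).
\]
Cut it off to a small fixed neighborhood of $y(t)$. Here $S$ solves the Riccati equation that makes the eikonal error $O(|x-y(t)|^3)$, and $a$ solves the transport equation on the ray. Initially $S=iI$ and $a=1$. At each reflection, the two phases are matched to second order on $\RR\times\pa\OO$, and the amplitude changes sign.

The graph of $S(t)$ is the image of the graph of $iI$ under the linearized flow, which is real and symplectic. Consequently $S$, $(\Im S)^{-1}$, $a$, and the first two time derivatives of $S$ and $a$ are bounded by $e^{CT}$. In $L^2$ estimates, each factor $|x-y(t)|$ therefore contributes at most $e^{CT}r^{-1/2}$.

Let $v$ be the sum of the beams. In the interior, the error terms have the sizes $r^2|x-y(t)|^3$, $r|x-y(t)|$ and $1$. On the boundary, the phases disagree at third order and the amplitudes at first order. Thus
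\[
\|(\pa_t^2-\Delta)v\|_{L^1([0,T];L^2(\Omega))}+\|v\|_{H^1([0,T]\times\pa\OO)}\le e^{CT}r^{1/2}.
\]

Let $u=e^{-it\sqrt P}g_z$. By \eqref{e:freq}, the Cauchy data of $u$ and $v$ at $t=0$ differ by $O(r^{1/2})$ in the energy norm. The energy estimate for the Dirichlet problem with $H^1$ boundary data \cite{LLT} gives
\[
\|\pa_t(u-v)(T)\|\le e^{CT}r^{1/2}.
\]
Now $(1-\chi)v=0$, and $\pa_tu=-ir|\eta|u+O(r^{1/2})$ by \eqref{e:freq}. Hence $\|(1-\chi)u(T)\|\le e^{CT}r^{-1/2}$. For large $b_0$ this is at most $1/8$, while $\|u(T)\|=\|g_z\|\ge7/8$.
\end{proof}

\subsection{The rank of the propagator}

\begin{proof}[Proof of Theorem~\ref{t:count}]
Fix an obstacle that has a regular trapped ray and satisfies the conclusion of Theorem~\ref{t:bound}. We bound $N(4r,A)$ from below, which suffices. We may assume $2\le A\le\sqrt r$, because $N$ is increasing in $A$ and $r^{m_r/\sqrt r}\to1$.

Define the entire function
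\[
p(\lambda)=(\pi r)^{-1/2}\int_{r/2}^{2r}e^{-(\lambda-\mu)^2/r}\,d\mu.
\]
For $|\Im\lambda|\le\sqrt r$ we have $|p(\lambda)|\le3\exp(-\dist(\Re\lambda,[r/2,2r])^2/r)$. On the real axis $0\le p\le1$, and $p=1+O(e^{-cr})$ on $[3r/4,3r/2]$. Put
\[
T=C_3\Bigl(1+\frac{m_r\log r}{A}\Bigr),\qquad W=\frac1{\pi i}\int_{\Im\lambda=1}e^{-iT\lambda}p(\lambda)\,\chi R(\lambda)\chi\,\lambda\,d\lambda,
\]
with $C_3$ to be chosen. If $A\ge2b_0C_3m_r$ and $r$ is large, then $r\ge e^{b_0T}$. We evaluate $W$ in two ways.

First use the spectral theorem, and move the contour in each scalar integral to $\Im\lambda=-\sqrt r$. This gives
\[
W=\chi e^{-iT\sqrt P}p(\sqrt P)\chi+o(1)
\]
in operator norm. So $\|W\|\le1+o(1)$. By \eqref{e:freq} we have $p(\sqrt P)g_z=g_z+o(1)$. Hence $\|Wg_z\|\ge1/2$ for all $z$ in the ball $\mathcal B$ of radius $e^{-b_0T}$ from Lemma~\ref{l:beam}.

Next use the continued resolvent. The resonances with $r/8\le|\lambda|\le4r$ are the centers of excluded discs whose radii add up to $O(1/r)$, by \eqref{e:upper}. So we can choose
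\[
\alpha\in[r/4-1,r/4],\qquad \beta\in[3r,3r+1],\qquad A'\in[A-1,A]
\]
such that Theorem~\ref{t:bound} applies on the sides and the bottom of the rectangle $[\alpha,\beta]+i[-A',1]$. Replace the top of this rectangle, in the integral defining $W$, by its other three sides.

The vertical sides and the two remaining half lines contribute $o(1)$, because of the decay of $p$. By \eqref{e:RfromL}, the bottom contributes at most
\[
r^{Cm_r}e^{(C-T)A'},
\]
which is $o(1)$ if $C_3$ is large. Therefore $W=W_0+o(1)$, where $W_0$ is a sum of residues and
\[
\rank W_0\le N(4r,A).
\]

For large $r$ we now have $\|W_0\|\le2$, and $\|W_0g_z\|\ge1/4$ for $z\in\mathcal B$. The resolution of the identity by coherent states gives
\[
\frac{|\mathcal B|}{16}\le\int_{\RR^{2d}}\|W_0g_z\|^2\,dz\le\Bigl(\frac{2\pi}r\Bigr)^d\|W_0\|_{\rm HS}^2\le4\Bigl(\frac{2\pi}r\Bigr)^dN(4r,A).
\]
Since $|\mathcal B|=ce^{-2db_0T}\ge c'r^{-Cm_r/A}$, the theorem follows.
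\end{proof}

\section{Completeness of the resonant states}

In this section $d\ge3$ is odd.

\subsection{The Lax--Phillips space}

We recall what we need from \cite[Chapters III--V]{LP}. Let $\HH_0$ be the space of finite energy Cauchy data on $\RR^d$, and let $\HH$ be the corresponding space for the Dirichlet problem in $\Omega$. Extension by zero embeds $\HH$ in $\HH_0$. The wave groups $U_0(t)$ and $U(t)$ are unitary on these spaces.

The translation representation is the unitary map from $\HH_0$ onto $L^2(\RR\times\Sph)$ given by
\begin{equation}\label{e:radon}
(g_1,g_2)\mapsto k(s,\omega)=c_d\bigl(\pa_s^{(d+1)/2}\mathcal Rg_1-\pa_s^{(d-1)/2}\mathcal Rg_2\bigr),
\end{equation}
where $\mathcal R$ is the Radon transform. It turns $U_0(t)$ into the shift $k(s-t,\omega)$. A free solution vanishes on the cone $\{|x-y|<\pm t\}$ if and only if $k$ is supported in $\{\pm(s-y\cdot\omega)\ge0\}$.

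Let $\Hull$ be the convex hull of $\OO$, and let $H(\omega)=\max_{y\in\OO}y\cdot\omega$. Define the outgoing and incoming subspaces by the support of $k$:
\[
\DD_+:\ s\ge H(\omega),\qquad\qquad \DD_-:\ s\le-H(-\omega).
\]
Thus $\DD_\pm$ consists of the free waves that vanish on $\{\dist(x,\Hull)<\pm t\}$. These are orthogonal subspaces of $\HH$. For $t\ge0$, the operator $U(\pm t)$ agrees with $U_0(\pm t)$ on $\DD_\pm$ and maps it into itself. The Lax--Phillips space and semigroup are
\[
\KK=\HH\ominus(\DD_+\oplus\DD_-),\qquad Z(t)=\Pi U(t)|_\KK,
\]
where $\Pi$ is the orthogonal projection onto $\KK$.

Using $B_\rho$ in place of $\Hull$ gives spaces $\DD_\pm^\rho\subset\DD_\pm$ and $\KK^\rho\supset\KK$, and a semigroup $Z^\rho(t)=e^{tG}$. For $g\in\KK^\rho$ we have $Z^\rho(t)g=U(t)g$ in $B_\rho$. The resolvent of $G$ is meromorphic in $\CC$. Its poles have finite rank and lie at the points $-i\lambda$, where $\lambda$ is a resonance.

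By a \emph{resonant state} we mean $\Pi g$, where $g$ is a generalized eigenvector of $G$. The nonzero resonant states are generalized eigenvectors of $Z(t)$. Indeed, such a $g$ lies in the range of $Z^\rho(2\rho)$. That range is orthogonal to $\DD_-$, because $U(-2\rho)\DD_-\subset\DD_-^\rho$. On $\KK^\rho\cap\DD_-^\perp$ we have $\Pi Z^\rho(t)=Z(t)\Pi$.

\begin{theorem}\label{t:complete}
Almost surely, the resonant states span a dense subspace of $\KK$. Moreover, almost surely the following holds: if $g\in\HH$ is orthogonal to $\DD_-$ and the energy of $U(t)g$ in $B_\rho$ decays faster than every exponential, then $g\in\DD_+$.
\end{theorem}

\begin{remark}
The convex hull cannot be replaced by a larger ball. The generalized eigenvectors of $G$ are all orthogonal to the nonzero subspace $\DD_-\ominus\DD_-^\rho$ of $\KK^\rho$.
\end{remark}

\subsection{Waves that leave in finite time}

The following statement holds for every obstacle in our family, and also for $\OO_0$.

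\begin{proposition}\label{p:noexit}
Suppose that $g\in\HH$ is orthogonal to $\DD_-$ and that $U(t)g$ vanishes in $B_\rho$ for all large $t$. Then $g\in\DD_+$.
\end{proposition}

\begin{proof}
We use two classical uniqueness theorems.

The first is the Holmgren--John theorem. Suppose that a solution of the wave equation over an open set vanishes near a point $y$ for all $t>t_0$. Then it vanishes near $x$ for $t>t_0+\ell$, where $\ell$ is the length of any path from $y$ to $x$ in that set.

The second is Helgason's support theorem \cite[Chapter I]{He}. Suppose that the Radon transform of a compactly supported function vanishes on all hyperplanes that miss a compact convex set. Then the function is supported in that set.

Let $u$ be the solution with data $g$, extended by zero to $\OO$. Let $T\ge0$ be the least time such that $u$ solves the free wave equation on $(T,\infty)\times\RR^d$. Let $u_+$ be the free solution that equals $u$ for $t\ge T$.

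The solution $u_+$ vanishes on $(T,\infty)\times\OO$. It therefore vanishes on the forward cone with vertex $(T,y)$, for every $y$ in the interior of $\OO$. So its data at time $T$ belong to $\DD_+$, and it remains to show that $T=0$.

Suppose $T>0$. Choose $\varepsilon>0$ smaller than $T$ and smaller than the least width of $\Hull$. Put $w=u-u_+$.

\emph{Step 1: for $t\ge T-\varepsilon$, the data of $w$ at time $t$ are supported in $\Hull$.} For $t\ge T$ they vanish, so let $t\le T$. They have compact support by finite speed of propagation.

They are orthogonal to $\DD_+$. Indeed, $U(T-t)$ and $U_0(T-t)$ agree on $\DD_+$, and $u$ and $u_+$ have the same data at time $T$.

They are also orthogonal to $\DD_-$. For the data of $u$ this holds because $U(-t)\DD_-\subset\DD_-$. For the data of $u_+$ it holds because their translation representative is supported in
\[
s\ge H(\omega)-\varepsilon>-H(-\omega).
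\]

So the representative of the data of $w$ is supported in $-H(-\omega)\le s\le H(\omega)$. This set is invariant under $(s,\omega)\mapsto(-s,-\omega)$, and the two terms in \eqref{e:radon} have opposite parity under this map. Hence each term vanishes outside the set. The two Radon transforms have compact support in $s$, so they vanish there too. Helgason's theorem now gives the claim.

\emph{Step 2: $w$ vanishes somewhat before time $T$.} Let $x\in\Omega$ and $t\le T$, and put $\ell(x)=\dist(x,\RR^d\setminus\Hull)$.

Suppose first that $\ell(x)>T-t$. The common data of $u$ and $u_+$ at time $T$ lie in $\DD_+$, so they vanish in the interior of $\Hull$. By finite speed of propagation, both solutions vanish near $(t,x)$.

Next, $\Omega$ is connected and has a compact $C^2$ boundary, so its intrinsic distance is at most a constant times the Euclidean distance. By Step 1 and the Holmgren--John theorem in $\Omega$, there is $C$ such that $w$ vanishes near $(t,x)$ when $t>T-\varepsilon+C\ell(x)$.

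Put $T'=T-\varepsilon/(1+C)$. If $t>T'$, one of these two cases applies to every $x$. So $w=0$ on $(T',\infty)\times\Omega$, and in particular $u_+$ vanishes on $(T',\infty)\times\pa\OO$. Then $u_+$ solves the interior Dirichlet problem with zero data at time $T$, so it vanishes on $(T',\infty)\times\OO$.

Thus $u=u_+$ on $(T',\infty)\times\RR^d$, which contradicts the choice of $T$.
\end{proof}

\subsection{Proof of completeness}

\begin{proof}[Proof of Theorem~\ref{t:complete}]
Fix an obstacle that satisfies the conclusion of Theorem~\ref{t:bound}. Let $g\in\HH$ be orthogonal to $\DD_-$, and let $u$ be the solution with data $g$. For $\Im\lambda>0$ define
\[
\hat u(\lambda)=\int_0^\infty e^{i\lambda t}u(t)\big|_{\Omega\cap B_\rho}\,dt\in L^2(\Omega\cap B_\rho).
\]
We claim that if $\hat u$ extends to an entire function, then $g\in\DD_+$. This contains the second assertion of the theorem.

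Let $u_0$ be the free solution with data $g$. Its representative is supported in $s\ge-\rho$, so $u_0$ vanishes in $B_\rho$ for $t>2\rho$. The function $v=u-(1-\psi)u_0$ solves the Dirichlet problem with data $\psi g$ and with an $L^2$ source supported in $[0,2\rho]\times B_\rho$. Consequently
\[
\hat u(\lambda)=R(\lambda)F_1(\lambda)\big|_{\Omega\cap B_\rho}+F_2(\lambda),
\]
where $F_1$ and $F_2$ are entire functions of exponential type with values in $L^2(\Omega\cap B_\rho)$.

By \eqref{e:upper}, each annulus $j\le|\lambda|\le j+1$ with $j$ large contains a circle about the origin on which Theorem~\ref{t:bound} applies. On these circles, \eqref{e:RfromL} gives $\|\hat u(\lambda)\|\le e^{C|\lambda|}$. By the maximum principle, $\hat u$ has exponential type. The Paley--Wiener theorem, applied to $e^{-t}u$, shows that $u$ vanishes in $B_\rho$ for large $t$. Proposition~\ref{p:noexit} now proves the claim.

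Finally, let $g'\in\KK$ be orthogonal to all resonant states. Then $g'$ is orthogonal to all generalized eigenvectors of $G$, so $(\mu-G^*)^{-1}g'$ is entire in $\mu$.

The time reversal $\Theta(g_1,g_2)=(g_1,-g_2)$ exchanges the incoming and outgoing subspaces. It therefore preserves $\KK$ and $\KK^\rho$, and it conjugates $G^*$ to $G$. So $g=\Theta g'$ lies in $\KK$, and $(\mu-G)^{-1}g$ is entire.

At $\mu=-i\lambda$, the first component of this function, restricted to $B_\rho$, is $\hat u(\lambda)$. By the claim, $g\in\KK\cap\DD_+=\{0\}$. Hence $g'=0$.
\end{proof}

\section{Examples and discussion of the results}

Take for $\OO_0$ two disjoint balls in $\RR^3$. For small $\varepsilon_0$ both components of $\OO$ are strictly convex, and there is exactly one periodic ray. Choose $m(n)\to\infty$ with $m_r=o(\log\log r)$. By \cite{Ge}, each fixed strip contains $O(r)$ resonances of modulus at most $r$. By Corollary~\ref{c:count}, the strip of width $\log\log r$ almost surely contains $r^{3-o(1)}$.

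The same happens for three well separated discs in the plane. There the fractal exponent of \cite{NSZ} gives way to the exponent $2$.

The order of the quantifiers matters in these examples. For one given smooth obstacle, a diagonal argument extends the fractal bound to some slowly widening strip. Corollary~\ref{c:count} shows that no rate of widening works on any open set of smooth obstacles of this kind. It also shows that no finite degree of smoothness gives the fractal bound in all fixed strips.

The exponent in Theorem~\ref{t:count} agrees with the heuristic \eqref{e:depth}. At frequency $r$, the deformation \eqref{e:model} acts like the barriers of \cite{DMW}, with $\beta$ comparable to $m_r$. Reaching depth $A$ then requires loops of length about $m_r\log r/A$. Near a hyperbolic orbit, the rays that remain for this long fill a volume $r^{-cm_r/A}$. We expect an upper bound of the same form for hyperbolic trapping, but we have not proved one, and our constant $C$ is not sharp.

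Theorems~\ref{t:count} and~\ref{t:complete} are almost sure statements, and they do not decide either question for a specified obstacle. Their proofs use randomness only through Theorem~\ref{t:bound}, so both conclusions hold for any obstacle that satisfies its estimate. Whether the resonant states of every smooth obstacle are complete remains open.

\end{document}
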